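\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\sT{\mathsf{T}}
\def\bc{\mathbf{c}}
\def\one{\mathbf{1}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\nb}[1]{\|#1\|_{\boxplus}}
\newcommand{\wh}{\widehat}
\newcommand{\opsi}{\overline{\psi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

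\title{Reflection Positivity and the Virasoro Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Virasoro algebra emerges from reflection positivity on the square lattice. The result holds for every finite-spin, nearest-neighbor model whose bond weight is a positive definite matrix with positive entries, whenever the Gibbs measure is unique. We assume no exact solution, no correlation inequality, and no a priori bound. We write the logarithm of the transfer matrix as the sum of a quasi-local energy density, and prove that the rescaled correlations of this density are precompact. Every limit is a mixture of unitary Virasoro correlation functions. The two chiral central charges lie in the Friedan--Qiu--Shenker set, and their sum is a constant of the model. The main tool is an estimate that plays two perpendicular reflections against each other.
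\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Reflection positivity has entered the theory of phase transitions in two different ways. The condition of Osterwalder and Schrader \cite{OS} became a tool of lattice statistical mechanics through infrared bounds and chessboard estimates \cite{FSS,FILS}. Jaffe and Janssens \cite{JJ} characterized the interactions to which these methods apply: the matrix of couplings across the mirror has to be positive semidefinite.

The second use is in the continuum. Belavin, Polyakov, and Zamolodchikov \cite{BPZ} described planar critical points by a holomorphic stress tensor $\sT(z)$, whose modes generate the Virasoro algebra. Its vacuum correlations at central charge $c$ are fixed by the recursion
\begin{multline}\label{eq:BPZ}
\lra{\sT(z)\sT(z_1)\cdots\sT(z_n)}
=\sum_j\frac{c/2}{(z-z_j)^4}\Big\langle\prod_{k\neq j}\sT(z_k)\Big\rangle\\
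+\sum_j\Big(\frac{2}{(z-z_j)^2}+\frac{\partial_{z_j}}{z-z_j}\Big)\lra{\sT(z_1)\cdots\sT(z_n)}\,.
\end{multline}
Friedan, Qiu, and Shenker \cite{FQS} proved that a representation of this algebra with a lowest weight vector can be unitary, and hence that \eqref{eq:BPZ} can be reflection positive, only if $c$ belongs to
\[
\cU=\Big\{1-\frac{6}{m(m+1)}\,;\ m=2,3,4,\dots\Big\}\cup[1,\infty)\,.
\]

To apply their theorem to a lattice model, one has to know that the model produces the field $\sT$. This is usually taken as a hypothesis. A lattice has no continuous translations, so Noether's theorem offers no candidate for $\sT$, and the logarithm of the transfer matrix is not known to be a local Hamiltonian. In this paper we derive the field $\sT$ from reflection positivity itself.

\subsection{The Results}
Let $\mathcal S$ be a finite set. A configuration $s\colon\Z^2\to\mathcal S$ has the weight $\prod w(s_u,s_v)$, where the product runs over nearest neighbors. Single-site weights can be absorbed in $w$. We assume throughout that:
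\begin{itemize}
\item[W1.] The matrix $w$ is symmetric and positive definite, with strictly positive entries.
\item[W2.] There is only one Gibbs measure $\mu$.
\end{itemize}
These conditions hold for the critical Potts models with $q\leq4$ \cite{DST}. They also hold for the Blume--Capel model wherever its spontaneous magnetization vanishes, which includes its tricritical points \cite{GKP}.

Let $T=e^{-H}$ be the row-to-row transfer operator on the physical Hilbert space $\cH$, let $\Omega$ be the vacuum, and let $U=e^{iP}$ be the translation along a row. These are recalled in \S\ref{sec:transfer}. We write $z=x+it$ for a point of the plane.

\begin{theorem}[\bf Energy Density]\label{thm:A}
There are bounded self-adjoint operators $h_x=U^xh_0U^{-x}$ with $\sum_xh_x=H$ weakly on the domain of $H$. For every $m$ there is an observable $h^{(m)}$, depending on the spins in $[-1,1]\times[-m,m]$, whose operator $\wh{h^{(m)}}$ satisfies
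\be\label{eq:quasilocal}
\|T^{m^2}(h_0-\wh{h^{(m)}})T^{m^2}\|=O(m^{-\infty})\,.
\ee
\end{theorem}

Here $O(m^{-\infty})$ means $O(m^{-N})$ for every $N$. For $t_1<\dots<t_n$, set
\[
\lra{h(z_1)\cdots h(z_n)}=\lra{\Omega,h_{x_1}T^{t_2-t_1}h_{x_2}\cdots T^{t_n-t_{n-1}}h_{x_n}\Omega}\,.
\]
We call $(z_1,\dots,z_n)$ a \emph{chain} if both $x_j$ and $t_j$ increase strictly with $j$. Let $V_n^{c_+,c_-}$ denote the $n$-point function of $-(\sT+\overline\sT)/2\pi$, where $\sT$ obeys \eqref{eq:BPZ} with $c=c_+$, and $\overline\sT$ is an independent antiholomorphic copy with $c=c_-$. We omit integer parts from the notation.

\begin{theorem}[\bf Virasoro Symmetry]\label{thm:B}
There is a number $c=c(w)\geq0$ with the following property. Every sequence $L\to\infty$ has a subsequence along which, for all $n$ and locally uniformly on chains,
\be\label{eq:main}
L^{2n}\lra{h(Lz_1)\cdots h(Lz_n)}\longrightarrow\int V_n^{c+\delta,\,c-\delta}(z_1,\dots,z_n)\,d\nu(\delta)\,.
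\ee
Here $\nu$ is a symmetric probability measure, and $c\pm\delta\in\cU$ for every $\delta$ in its support.
\end{theorem}

For $n\leq3$ the right side does not depend on $\nu$, so no subsequence is needed. In particular
\[
\lim_{L\to\infty}L^4\lra{h(0)h(Lz)}=\frac{c}{4\pi^2}\,\Re\frac1{z^4}\,.
\]

\begin{corollary}[\bf Quantization]
The constant $c$ is the mean of two elements of $\cU$. Thus either $c=0$ or $c\geq1/4$. If one of the limits \eqref{eq:main} has a four-point function that factorizes as two pairs of points are separated, then $c\in\cU$.
\end{corollary}

Indeed, factorization says that $\nu$ has variance zero. The last result shows that $c>0$ as soon as some bounded observable has scale-dependent correlations at arbitrarily large scales. An example is the sign of the magnetization of a box in the critical Ising model, see \cite{CGN}.

\begin{theorem}[\bf Vanishing Central Charge]\label{thm:C}
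Suppose that $c=0$. If $X_L$ depends on the spins in $[0,L]^2$ and $|X_L|\leq1$, then
\[
\lra{\wh X_L\Omega,(T^L-T^{2L})\wh X_L\Omega}\to0\,.
\]
\end{theorem}

\begin{remark}
We expect that $\nu$ is always concentrated at $\delta=0$, but we do not prove this. The convergence \eqref{eq:main} is asserted on chains only; they form an open set, which determines the rational functions $V_n$. Finally, $c$ is the central charge of the particular density $h$. We do not identify it with the coefficient of the finite-size Casimir energy.
\end{remark}

\subsection{Earlier Work}
Lattice stress tensors go back to Kadanoff and Ceva \cite{KC}. Koo and Saleur \cite{KS} conjectured that the Fourier modes of the energy density of certain critical chains converge to Virasoro generators. Osborne and Stottmeister \cite{OSt} proved such a statement for free fermions. Chelkak, Glazman, and Smirnov \cite{CGS} defined a discrete stress tensor for the loop $O(n)$ model by deforming the lattice, and proved its convergence in the Ising case.

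Conformal invariance is known for the Ising model \cite{CHI}. Recent preprints treat its weak perturbations \cite{OAI1}, the six-vertex height function \cite{ADHLM}, and random-cluster interfaces \cite{OAI2}. All of these concern solvable models or models close to them. In \cite{ADHLM}, reflection positivity is used to prove approximate harmonicity, and our \S\ref{sec:two} is in that spirit.

Diagonal mirrors were recently used to derive rotation invariance \cite{Qiu,Rot3}; see also \cite{RotPhi}. We claim no novelty for the spectrum condition of Lemma~\ref{lem:cone}, or for the continuation in the angle in Proposition~\ref{prop:two}, whose idea goes back to \cite{BEG}. Barata and Fredenhagen \cite{BF} used polynomials in the transfer matrix as a substitute for locality. The monotonicity in \S\ref{sec:corner} is a lattice relative of Zamolodchikov's $c$-theorem \cite{Zam}, and the algebra in \S\ref{sec:OPE} is that of L\"uscher and Mack \cite{LM}.

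\subsection{Overview of the Present Paper}
In \S\ref{sec:transfer} we collect the consequences of reflection positivity that we need. In \S\ref{sec:energy} we construct $h$ from the logarithms of transfer matrices in which one or two bonds are cut. We approximate these logarithms by observables. This allows us to use $h$ when time runs horizontally, and it proves Theorem~\ref{thm:A}.

The central estimate is Theorem~\ref{thm:corner}. It concerns the energy $\psi_x$ to the right of $x$. A horizontal mirror makes the correlations of $\psi$ positive, while a vertical mirror makes them negative. Together they force $\psi$ to have scaling dimension at least one. The argument tolerates an arbitrary observable placed at the four corners of a rectangle of random size. In \S\ref{sec:chains} we use this freedom to bound all correlations of $h$.

In \S\ref{sec:two} and \S\ref{sec:OPE} we show that the limits are harmonic and rational, and that they obey the Virasoro operator product expansion. In \S\ref{sec:central} we determine the central term, and prove Theorems~\ref{thm:B} and~\ref{thm:C}.

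\section{Transfer Operators and Mirrors}\label{sec:transfer}

\subsection{Observables}
An \emph{observable} is a function of finitely many spins. Let $\tau_{x,t}$ denote translation. Let $\theta$ and $\vartheta$ be the antilinear reflections in the lines $t=0$ and $x=0$, and let $F^\flat$ be the image of $F$ under $x\leftrightarrow t$.

By W2, the measure $\mu$ is tail trivial and has all lattice symmetries. It is reflection positive with respect to every row, column, and diagonal of sites. Indeed, it is the limit of the Gibbs measures on finite symmetric domains, in which fixing the spins on such a line decouples the two sides.

For a finite interval $I\subset\Z$, the transfer matrix
\[
T_I(s,s')=\prod_{x\in I}w(s_x,s'_x)\prod_{x,x+1\in I}\sqrt{w(s_x,s_{x+1})\,w(s'_x,s'_{x+1})}
\]
is positive definite. For a local operator $B$ on $\bigotimes_x\C^{\mathcal S}$, the operator $\alpha(B)=T_IBT_I^{-1}$ is independent of large $I$. Its support exceeds that of $B$ by at most two sites on each side.

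If $F=\prod_tf_t$, where $f_t$ depends on row $t$, we put $\wh F=\prod_t\alpha^t(f_t)$, with $t$ increasing from left to right. We extend this by linearity. Then $\wh{\theta F}=\wh F^*$. Also $\wh{FF'}=\wh F\,\wh{F'}$ if $F$ lies below $F'$, or if their horizontal distance is large compared with their joint vertical extent. Every local operator $B$ is of the form $\wh F$, with the two-row observable $F(s,s')=(BT_I)(s,s')/T_I(s,s')$.

It follows that the Perron--Frobenius states of the $T_I$ converge as $I\uparrow\Z$ to a state $\omega$, with $\omega(\wh F)=\mu(F)$. Let $(\cH,\Omega)$ be its GNS representation. The formula $TB\Omega=\alpha(B)\Omega$ defines an injective positive contraction $T=e^{-H}$. The translation $U=e^{iP}$, with $|P|\leq\pi$, commutes with $T$. Comparing the matrix entries with those of a power of $T_I$ gives
\be\label{eq:sup}
\|T^m\wh FT^m\|\leq\|F\|_\infty\,,\qquad\text{for $F$ supported in }|t|\leq m\,.
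\ee
By W2, the conditional expectation of $F$ given two distant rows tends to $\mu(F)$ uniformly. The same comparison therefore gives
\be\label{eq:unique}
\lim_{r\to\infty}\|T^rBT^r-\omega(B)T^{2r}\|=0\,,\qquad\text{for local }B\,.
\ee

If $F$ is supported in $x\geq0$, we call $[F]=\wh{F^\flat}\Omega$ its \emph{side vector}. Side vectors satisfy
\[
\mu(\vartheta F\cdot F')=\lra{[F],[F']}\,,\qquad[\tau_{x,t}F]=T^xU^t[F]\,.
\]
For $F$ supported in the quadrant $x,t\geq0$, let
\[
\nb F^4=\mu(F\cdot\vartheta F\cdot\theta F\cdot\theta\vartheta F)\,.
\]
Two applications of the Schwarz inequality give
\be\label{eq:holder}
|\mu(F_1\cdot\vartheta F_2\cdot\theta F_3\cdot\theta\vartheta F_4)|\leq\prod_i\nb{F_i}\,.
\ee
Hence $\nb\cdot$ is a seminorm, and $\|(\vartheta F_1\cdot F_2)^\wedge\Omega\|\leq\nb{F_1}\nb{F_2}$. Since $T$ is a contraction, $\nb F$ does not increase when $F$ is translated away from the axes.

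\subsection{The Spectrum Condition}

\begin{lemma}[\bf Light Cone]\label{lem:cone}
On the joint spectrum $(E,k)$ of $(H,P)$, one has $|k|\leq CE$ and $|k|\leq E+CE^3$.
\end{lemma}

\begin{proof}
Put $\zeta=e^{-E+ik}$. Let $F$ be supported in $t\geq|x|$, and let $\rho$ be the spectral measure of $\wh F\Omega$. Every observable has a vertical translate of this kind, so these measures determine the spectrum. For $j,l\geq0$,
\[
\int\zeta^j\overline\zeta{}^l\,d\rho=\mu(\theta F\cdot\tau_{1,1}^j\tau_{-1,1}^lF)\,.
\]
In the Hilbert space of the mirror $x+t=0$, the translation $\tau_{-1,1}$ is unitary, and $\tau_{1,1}=\tau_{1,0}\tau_{1,0}^*$ is a positive contraction. Hence
\[
\int|p(\zeta)|^2d\rho\leq C_F\sup_{[0,1]}|p|\ \sup_{|\zeta|\leq1}|p|
\]
for every $p$ in the disk algebra. The choice $p=(1-\zeta)^n$, with $n\to\infty$, shows that $|1-\zeta|\leq\sqrt2$ on the support of $\rho$.

Next take $p=(1-\zeta^2)\cos(n\log u)$, with $u=(1-\zeta)/(1+\zeta)$. The right side is $O(e^{n\pi/2})$, while $|\cos(n\log u)|\geq\sinh(n|\arg u|)$. Therefore $|\arg u|\leq\pi/4$, which means that $|\sin k|\leq\sinh E$. These two facts imply the lemma.
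\end{proof}

We use two consequences repeatedly. First, $u\mapsto U^{Lu}T^{L}$ is bounded and analytic in a fixed strip, uniformly in $L$; in particular $\|(U^d-1)T^t\|\leq C|d|/t$. Second, splitting the spectrum at $|k|=1/y$ gives
\be\label{eq:shift}
\|T^x\xi\|^2\leq2\,|\lra{\xi,T^{2x}U^y\xi}|+3e^{-x/Cy}\|\xi\|^2\,.
\ee
Applied to a side vector, \eqref{eq:shift} lets us displace an observable vertically from its mirror image, so that the two no longer share any rows.

\section{The Energy Density}\label{sec:energy}

\subsection{Cutting Bonds}
Let $\beta$ be a set of one or two bonds of a long interval $\Lambda$. Let $Q$ be multiplication by the product of $w^{-1/2}$ over these bonds. Then $T_\beta=QT_\Lambda Q$ is the tensor product of the transfer matrices of the pieces into which $\beta$ cuts $\Lambda$. Define
\[
V_\beta=\log T_\Lambda-\log T_\beta\,.
\]
Write $T_\Lambda=R^*R$, where $R$ is $\bigotimes w^{1/2}$ (with the matrix square root) times the diagonal factor. Then $RQ^{\pm1}R^{-1}$ is a local operator, independent of $\Lambda$. So $C^{-1}T_\Lambda\leq T_\beta\leq CT_\Lambda$. The logarithm is operator monotone, and hence $\|V_\beta\|\leq C$.

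\begin{lemma}[\bf Quasi-Locality]\label{lem:cut}
As $\Lambda\uparrow\Z$, the matrix elements of $V_\beta$ between local vectors converge to those of a bounded operator $V_\beta$ on $\cH$. Fix $E_0>0$. For every $m$ there is a real observable $v$, depending on the spins at the ends of the bonds $\beta$ in the rows $0,\dots,m$, such that uniformly in $\beta$,
\[
\|v\|_\infty\leq C^m,\qquad\|(V_\beta-\wh v)\one_{H\leq E_0}\|=O(m^{-\infty})\,.
\]
Moreover $V_\beta-\omega(V_\beta)\to0$ weakly as the bonds $\beta$ recede to infinity.
\end{lemma}

\begin{proof}
Work in finite volume, and divide both matrices by $\|T_\Lambda\|$. Denote their spectral projections by $\Pi_\lambda$ and $\Pi'_{\lambda'}$, and set
\[
\Gamma(\varphi)=\sum_{\lambda,\lambda'}\varphi(\log\lambda'-\log\lambda)\,\Pi'_{\lambda'}\Pi_\lambda\,.
\]
Then $\Gamma(-y)=V_\beta$ and $\Gamma(e^{ny})=K_n:=T_\beta^nT_\Lambda^{-n}$. For every $n\in\Z$, the operator $K_n$ is local and independent of $\Lambda$. For $n>0$ it equals $Q\,\alpha(Q^2)\cdots\alpha^{n-1}(Q^2)\,\alpha^n(Q)$, so it comes from an observable bounded by $C^n$. If $e^{Ny}\varphi(y)=\int g(s)e^{isy}ds$, then
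\be\label{eq:doi}
\Gamma(\varphi)=\int g(s)\,T_\beta^{is}K_{-N}T_\Lambda^{-is}\,ds\,,\qquad
\|\Gamma(\varphi)\|\leq C_N\|e^{Ny}\varphi\|_{H^1(\R)}\,.
\ee

On the subspace $\lambda\geq e^{-E_0-1}$, only values $y\leq y_0-2$ occur, for some constant $y_0$. Approximate $-y$ by
\[
p_m(y)=-y_0+\sum_{j=1}^m\frac{(1-e^{y-y_0})^j}{j}\,.
\]
Let $\varphi$ be $p_m+y$, cut off smoothly between $y_0-2$ and $y_0-1$. Then $\|e^{Ny}\varphi\|_{H^1}=O(m^{1-N})$. The coefficients of $p_m$, as a polynomial in $e^y$, are bounded by $C^m$. So $\Gamma(p_m)=\wh v$ has the stated properties in finite volume.

Replace the spectral projection by a continuous function of $T_\Lambda$. The estimate then passes to every limit point of $V_\beta$. As $E_0$ is arbitrary, the limit point is unique. By tail triviality, $\wh v-\omega(\wh v)\to0$ weakly as $\beta$ recedes, which gives the last claim.
\end{proof}

\subsection{The Energy of an Interval}

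\begin{definition}[\bf Energy Density]
Let $I$ be the interval between the bonds $a$ and $b$, and let $E_I=-\log T_I$. Define
\[
h(I)=E_I+\tfrac12(V_a+V_b)-V_{ab}-\mathrm{const}\,,
\]
with the constant chosen so that $\omega(h(I))=0$. Put $h_x=h(\{x\})$.
\end{definition}

\begin{proposition}[\bf Conservation]\label{prop:cons}
One has $h(I)=\sum_{x\in I}h_x$, and $\|h(I)(1+H)^{-1}\|\leq C$. On the domain of $H$, the weak limits
\[
\psi_x=\sum_{y\geq x}h_y\,,\qquad\opsi_x=\sum_{y<x}h_y
\]
exist, and $\psi_x+\opsi_x=H$.
\end{proposition}

\begin{proof}
In finite volume, let $E_{<a}$ and $E_{>a}$ belong to the two sides of $a$. Then $E_\Lambda+V_a=E_{<a}+E_{>a}$ and $E_\Lambda+V_{ab}=E_{<a}+E_I+E_{>b}$. Up to a constant,
\[
h(I)=\tfrac12(E_{>a}-E_{<a})-\tfrac12(E_{>b}-E_{<b})\,,
\]
which is additive in $I$. The three terms in $E_\Lambda+V_{ab}$ commute, so $0\leq E_I-\min E_I\leq E_\Lambda+V_{ab}-\min(E_\Lambda+V_{ab})$ as commuting operators. This gives the bound, both for $E_I-\omega(E_I)$ and for $h(I)$.

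The sums $h(I)\Omega$ are bounded, so $h_0\Omega=(1-U)\chi$ for some vector $\chi$. By tail triviality, $U^x$ tends weakly to the projection on $\Omega$ as $|x|\to\infty$. Hence $h(I)\Omega\to0$ weakly whenever both ends of $I$ recede to infinity.

Let $B$ be local. If $B$ is supported outside $I$, it commutes with $E_I$. If it is supported inside $I$, then $[h(I),B]=[H+\frac12(V_a+V_b),B]$. By Lemma~\ref{lem:cut}, the commutators of $B$ with the $V$'s tend weakly to zero. So $h(I)B\Omega$ tends weakly to $0$ in the first case, and to $HB\Omega$ in the second. The local vectors form a core for $H$, since they are dense and invariant under $T$.
\end{proof}

Use Lemma~\ref{lem:cut} with $E_0=1$. On the subspace $H>1$, the factor $T^{m^2}$ beats the bound $\|\wh vT^m\|\leq C^m$. We obtain real observables $k_I=e_I+v_I$ with
\be\label{eq:kI}
\|(h(I)-\wh{k_I})T^{m^2}\|=O(m^{-\infty})\,,\qquad\text{uniformly in }I\,.
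\ee
Here $e_I=\theta e_I$ lives in the rows $|t|\leq1$ and represents $E_I-\omega(E_I)$. The observable $v_I$ lives in the rows $0,\dots,m$, and $\|v_I\|_\infty\leq C^m$. Both extend at most one column beyond $I$. The observable
\[
h^{(m)}=\tfrac12(k_{\{0\}}+\theta k_{\{0\}})
\]
is invariant under $\theta$ and $\vartheta$, is bounded by $C^m$, and satisfies \eqref{eq:quasilocal}. This proves Theorem~\ref{thm:A}.

\subsection{Changing the Direction of Time}
Let $A$ be an observable in the first quadrant with $\nb A\leq1$, and let $L$ be a positive integer. For $M\geq0$ put
\be\label{eq:xi}
\xi_M=T^L\,(\tau_{-1,0}\vartheta A\cdot\tau_{M,0}A)^\wedge\,\Omega\,.
\ee
A matrix element between two such vectors describes four mirror copies of $A$, placed beyond the corners of a rectangle.

\begin{proposition}[\bf Side Representation]\label{prop:side}
Let $m\geq2$ and $L\geq4m^2$. There are uniformly bounded vectors $\Xi(b,N,s)$, for $b\geq0$ and $0\leq s\leq N$, with the following property. For $x\geq2m^4$, $s\leq s'$, and $M=a+x+b$,
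\begin{multline*}
\lra{\opsi_aT^s\xi_M,\,T^{s'-s}\psi_{a+x}T^{N-s'}\xi_M}\\
=\lra{\Xi(a,N,s),T^{x+1-2m^4}\,\Xi(b,N,s')}+O(m^{-\infty})\,.
\end{multline*}
The constants depend only on $w$. For $A=1$ one has $\Xi(b,N,s)=U^s\Xi$.
\end{proposition}

\begin{proof}
We may take $m$ large. Let $D=\tau_{b,N+L}A\cdot\theta\tau_{b,L}A$ be the right half of the environment, and let $I=[0,R)$. For an observable $F$, write
\[
\Xi_F=[\tau_{m^4,0}(\tau_{0,s}F\cdot D)]\,.
\]
Suppose that $F$ lives in $x\geq-1$, $|t|\leq m$, and that $\|F\|_\infty\leq C^m$. We claim that
\be\label{eq:transfer}
\|\Xi_F\|\leq C\|T^{m^2}\wh FT^{m^2}\|+O(m^{-\infty})\,.
\ee
To see this, apply \eqref{eq:shift} with $x=m^4-1$ and $y=3m^2$. By \eqref{eq:sup}, the last term is at most $C^{2m}e^{-m^2/C}$. In the first term, $F$ and its mirror image are $3m^2$ rows apart, and both are at least $m^2$ rows from the environment. Read with time running vertically, this term is at most $2\|T^{m^2}\wh FT^{m^2}\|^2$, by \eqref{eq:holder}.

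By \eqref{eq:transfer}, the vector $\Xi_{v_I}$ is bounded and $\Xi_{v_I-\theta v_I}=O(m^{-\infty})$. The square of the norm of $\Xi_{e_I}$ is a matrix element of two commuting operators $E_J-\omega(E_J)$. It is bounded by the proof of Proposition~\ref{prop:cons}.

Now truncate $\psi$ and $\opsi$ to intervals of lengths $R$ and $R'$, and use \eqref{eq:kI}. Up to $O(m^{-\infty})$, the left side becomes a $\mu$-expectation. It contains $k_I$ on the right and the mirror image of $\theta k_{I'}$ on the left. This is a scalar product of side vectors, in which we may replace $\theta k_{I'}$ by $k_{I'}$. Let $R\to\infty$ and then $R'\to\infty$, along a sequence for which all the $\Xi_{k_I}$ converge weakly.
\end{proof}

\section{The Corner Estimate}\label{sec:corner}

We now give the rectangle a geometrically distributed size. This keeps every row and every column available as a mirror. Let $q=e^{-1/L}$, and put
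\[
Z=(1-q)(1-qT)^{-1},\qquad\zeta_M=Z\xi_M\,,\qquad\eta_y=\one_{0\leq y\leq M}\,\psi_y\zeta_M\,.
\]
Write $\bE=(1-q)^2\sum_{M\geq0}q^M\sum_{y\in\Z}$. This gives total mass one to the pairs with $0\leq y\leq M$. Define
\begin{align*}
G(x,t)&=\Re\,\bE\lra{\eta_y,(qT)^{|t|}\eta_{y+x}}\,,\\
I(s,r)&=\sum_{x,t}\chi_s(x)\,e^{-|t|/r}\,G(x,t)\,,
\end{align*}
where $\chi_s(x)=(1-|x|/s)_+$ and $1\leq r\leq\infty$. If $\eta(W)$ is the sum of $\eta$ over the window $W=[y,y+s)$, then
\be\label{eq:window}
\sum_x\chi_s(x)G(x,t)=\frac1s\,\bE\,\|(qT)^{|t|/2}\eta(W)\|^2\,.
\ee
This is nonnegative and decreases with $|t|$. So $I(s,r)$ is nonnegative and increases with $r$.

\begin{theorem}[\bf Corner Estimate]\label{thm:corner}
For $1\leq s\leq s'\leq L$, with constants independent of $A$ and $L$,
\begin{itemize}
\item[a.] $|G(x,t)|\leq C(1+|t|)^{-5/4}$,
\item[b.] $I(s,r)\leq C$,
\item[c.] $I(s',r)\leq I(s,r)+Cs^{-1/2}+C(s'/L)^{1/2}$.
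\end{itemize}
\end{theorem}

\begin{proof}
For $x\geq1$, insert $\psi_y=H-\opsi_y$ in the left factor of $G$. This gives $G=e-D$, where $e$ contains $H$ and $D$ contains $\opsi_y$. Let $u(t)=G(0,t)$. Since $\|H\zeta_M\|\leq C/L$, we have
\be\label{eq:Gu}
|G(x,t)|\leq u(t)\leq C\,,\qquad|e(x,t)|\leq CL^{-1}\sqrt{u(t)}\,.
\ee

\emph{The vertical mirror.} For every summable, even, positive definite function $\varphi$ and every $p$,
\be\label{eq:sign}
\sum_t\varphi(t)D(x,t)\geq-C_p\|\varphi\|_1\,x^{-p}\,.
\ee
For bounded $x$, or bounded $L$, this is trivial. Otherwise expand both factors $Z$ in geometric series, and apply Proposition~\ref{prop:side} with $m=\min(x,L)^{1/5}$. Up to the stated error, the left side equals
\[
(1-q)^4q^x\sum_Nq^N\sum_{0\leq s,s'\leq N}\varphi(s-s')\,\lra{\Xi_{N,s},T^{x+1-2m^4}\Xi_{N,s'}}\,,
\]
where $\Xi_{N,s}=\sum_bq^b\,\Xi(b,N,s)$. This is nonnegative.

\emph{Proof of a.} The number $B=\sup_t(1+|t|)^{5/4}u(t)$ is finite. Let $t\leq L$ be large, and put $s=t^{1/3}$ and $x_0=t^{1/24}$. By Lemma~\ref{lem:cone},
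\[
\|T^{t/2}(\psi_y-\psi_{y'})\zeta_M\|\leq Cs/t\qquad\text{for }|y-y'|\leq s\,.
\]
If $M\geq2s$, each $y\in[0,M]$ is an endpoint of a window of length $s$ inside $[0,M]$. The pairs with $M<2s$ have mass $O(s^2/L^2)$. Compare $\eta_y$ with its window average, and use \eqref{eq:window}:
\[
st\,u(t)\leq C\sum_{x,t'}\chi_s(x)\chi_{2t}(t')\,G(x,t')+Cs^3/t\,.
\]
The terms with $|x|\leq x_0$ contribute at most $Cx_0B$. By \eqref{eq:sign} and \eqref{eq:Gu}, the others contribute at most $C+C(s/L)t^{3/8}\sqrt B$. Hence
\[
t^{5/4}u(t)\leq Ct^{-1/24}(1+B)\,.
\]
For $t\geq L$ we have $u(t)\leq q^{t-L}u(L)$. It follows that $B\leq C+B/2$, which proves a.

\emph{Proof of b and c.} We now have $u(t)\leq C(1+|t|)^{-5/4}e^{-|t|/2L}$. So $e$ and $D$ also obey the bound in a. Use \eqref{eq:sign} with $\varphi=e^{-|t|/r}\chi_{x^{10}}(t)$, and remove the cutoff by means of this bound. We get
\be\label{eq:sign2}
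\sum_te^{-|t|/r}D(x,t)\geq-Cx^{-2}\,.
\ee
Let $J=\max_{s\leq L}I(s,\infty)$. The Schwarz inequality and \eqref{eq:window} give
\be\label{eq:esum}
\Big|\sum_{x=1}^s\sum_te^{-|t|/r}e(x,t)\Big|\leq C(sJ/L)^{1/2}\,,\qquad s\leq L\,.
\ee
The function $\chi_s$ is an average of sharp cutoffs. Therefore $J\leq C+C\sqrt J$, which proves b. Since $\chi_{s'}-\chi_s$ is nonnegative and at most $\min(1,|x|/s)$, the inequalities \eqref{eq:sign2} and \eqref{eq:esum} also prove c.
\end{proof}

\begin{corollary}\label{cor:smear}
Replace $\vartheta A$ and $A$ in \eqref{eq:xi} by $\vartheta A_1$ and $A_2$, where $\nb{A_i}\leq1$. Fix $K,\varepsilon>0$. For $M\leq KL$, let $y\mapsto\Phi_M(y)\in\cH$ be supported in $0<y<M$, with second differences of norm at most $L^{-2}$. Then
\[
\sum_{M\leq KL}\Big|\sum_y\lra{T^{\varepsilon L}\Phi_M(y),h_y\zeta_M}\Big|\leq C_{K,\varepsilon}\,.
\]
\end{corollary}

\begin{proof}
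By polarization we may take $A_1=A_2$. Sum by parts, using $h_y=\psi_y-\psi_{y+1}$. Approximate the first difference of $\Phi_M$ by step functions on randomly shifted dyadic grids of mesh $s\leq L$. At mesh $s$ there are $O(L/s)$ windows $W$, with coefficients $O(s/L^2)$. By \eqref{eq:window} and Theorem~\ref{thm:corner}b, we have $\bE\|T^{\varepsilon L}\eta(W)\|^2\leq Cs/L$. So this mesh contributes $O((s/L)^{1/2})$, which is summable over dyadic $s$.
\end{proof}

\section{Bounds on Higher Correlations}\label{sec:chains}

Let $a_n(r)$ be the supremum of $\nb{\prod_j\tau_{z_j}h^{(m)}}$ over the chains $z_1,\dots,z_n$ for which both coordinates of $z_1$, and of each $z_{j+1}-z_j$, are at least $r$. Set $a_0=1$ and $p_n=5\cdot2^n$.

\begin{proposition}[\bf Chain Bound]\label{prop:chain}
For all $n$ and $K$,
\[
a_n(r)\leq C_{n,K}\,r^{-2n}\qquad\text{if }\ m^{p_n}\leq r\leq m^K\,.
\]
\end{proposition}

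\begin{proof}
First, $a_n(r)\leq C_n$ for $r\geq m^5$. Indeed, apply \eqref{eq:shift} to the side vector of the right half, with $x=r/2$ and $y=3m^2$. After the displacement all $4n$ factors are $3m^2$ rows apart, and \eqref{eq:quasilocal} applies.

Assume the proposition for $n-1$, and suppose that $r^{2n}a_n(r)\to\infty$ along a sequence. Choose $L\in[\sqrt r,r]$ to maximize $L^{6n}a_n(L)$, and write $a=a_n(L)$. The first bound shows that $L\geq r^{2/3}/C$. Hence
\be\label{eq:record}
L^{2n}a\to\infty\,,\qquad a_n(\varepsilon L)\leq C_\varepsilon\,a\quad\text{for every }\varepsilon>0\,.
\ee
Choose a chain that attains at least half of the supremum $a$. Let $A_{x,t}$ be the translate of its observable that has its first point at $(Lx,Lt)$. Then $\nb{A_{1,1}}\geq a/2$. For $\frac12\leq x\leq1$ and $|y|\leq\frac18$, the vectors
\[
v(x,y)=a^{-2}\,(\vartheta A_{x,1/2}\cdot A_{x,1/2-y})^\wedge\,\Omega
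\]
are bounded. With the side vector $\xi=[A_{x,1}\cdot\theta A_{x,1}]$, Lemma~\ref{lem:cone} gives
\[
\lra{v(x,-y),T^Lv(x,y)}=a^{-4}\lra{\xi,U^{-Ly}\xi}\geq\tfrac1{16}-C|y|\,.
\]
Fix a small $y>0$, and write $v=v(x,y)$. Then $\|T^{L/2}v\|$ is bounded below, uniformly in $x$. Let $Z$ be defined with the length $L/8$. The function
\[
f(x,u)=\lra{U^{Lu}v,Zv}
\]
is thus bounded below at $u=0$. It is bounded and analytic for $u$ in a fixed strip.

The lowest factor in $v$ is the first point of the right-hand chain. Split it off by means of \eqref{eq:quasilocal}:
\[
f(x,u)=a^{-2}\lra{T^{yL/2}U^{Lu}B,\ h_{L(x+u)}\,T^{(1/2-y)L}Zv}+O(m^{-\infty})\,.
\]
The vector $B$ contains a chain of $n$ points and a chain of $n-1$ points. So $\|B\|\leq CaL^{-2(n-1)}$. Up to a translation and a bounded factor, $T^{(1/2-y)L}Zv$ is a vector $\zeta_M$ of Corollary~\ref{cor:smear}, with $M=2L(x-\frac14)$. For smooth $\varphi$ supported in $(-\frac14,\frac14)$, that corollary gives
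\[
\int_{1/2}^1\Big|\int\varphi(x+u)f(x,u)\,du\Big|\,dx\leq\frac{C\|B\|}{a^2L^2}+o(1)\leq\frac{C}{aL^{2n}}+o(1)\to0\,.
\]
Along a subsequence, and for almost every $x$, all limit points of $f(x,\cdot)$ therefore vanish on an interval. By analyticity they vanish at $u=0$. This is a contradiction.
\end{proof}

From now on $m$ is a power of $L$, small enough for the number of points at hand. Errors $O(m^{-\infty})$ are then negligible. Put
\[
S_n^L(z_1,\dots,z_n)=L^{2n}\mu\Big(\prod_j\tau_{Lz_j}h^{(m)}\Big)\,.
\]
At distinct heights this agrees with the left side of \eqref{eq:main}, up to $o(1)$.

We say that a configuration \emph{splits} if a horizontal or vertical line divides it into two sets, each of which is a chain or the mirror image of a chain. Let $d$ be the smallest of the coordinate differences within the two sets and of the gap across the line. The Schwarz inequality and Proposition~\ref{prop:chain} give
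\be\label{eq:split}
\limsup_{L\to\infty}|S_n^L|\leq C_n\,d^{-2n}\,.
\ee
By Lemma~\ref{lem:cone}, $S_n^L$ is also analytic in the relative translation of the two sets, with uniform bounds.

\section{The Two-Point Function}\label{sec:two}

Let
\[
G_0(x,t)=\lra{\psi_0\Omega,T^{|t|}\psi_x\Omega}=\int e^{ikx-E|t|}\,d\rho\,.
\]
This is real, and even in both variables. For $A=1$, the function of \S\ref{sec:corner} is $G=q^{|x|+|t|}G_0$, and $e=0$.

\begin{proposition}\label{prop:two}
One has $|G_0(x,t)|\leq C/(1+x^2+t^2)$. In the two iterated sums
\be\label{eq:ab}
\mathsf a=\sum_x\sum_tG_0(x,t)\,,\qquad\mathsf b=\sum_t\sum_xG_0(x,t)\,,
\ee
the outer series converge absolutely. Every limit point of $L^2G_0(Lx,Lt)$ is harmonic away from the origin.
\end{proposition}

\begin{proof}
Let $L\to\infty$ in Theorem~\ref{thm:corner}b. With Lemma~\ref{lem:cone}, this gives $\rho(E\leq\varepsilon)\leq C\varepsilon^2$. Hence $|G_0|\leq Ct^{-2}$. Since $\opsi_x\Omega=-\psi_x\Omega$, Proposition~\ref{prop:side} reads
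\be\label{eq:sideG}
-G_0(x,t)=\lra{\Xi,T^{x+1-2m^4}U^t\,\Xi}+O(m^{-\infty})\,,\qquad x\geq2m^4\,.
\ee
Take $m=x^{1/5}$, and apply \eqref{eq:shift} with $y$ a small multiple of $x$. This gives
\[
|G_0(2x,0)|\leq Cx^{-2}+\tfrac18|G_0(x,0)|\,.
\]
Iterating, and using \eqref{eq:sideG} again, we find $|G_0|\leq Cx^{-2}$.

The sequence $\sum_tG_0(x,t)$ is positive definite, and by \eqref{eq:sign2} its positive part is summable. Its Fej\'er sums are nonnegative, so it is absolutely summable. The sequence $\sum_xG_0(x,t)$ is nonnegative. It is summable by Theorem~\ref{thm:corner}b and Fatou's lemma.

A limit point $G_\infty$ has a spectral representation in $t$ and, by \eqref{eq:sideG}, one in $x$. By Lemma~\ref{lem:cone}, both measures are supported in $|k|\leq E$. Both give mass $O(\Lambda^2)$ to $E\leq\Lambda$. In polar coordinates $(r,\phi)$, these representations continue $G_\infty$ to four overlapping vertical strips in the complex $\phi$-plane, with growth $O(e^{2|\Im\phi|})$. So $G_\infty$ is a trigonometric polynomial of degree two in $\phi$. By symmetry,
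\[
G_\infty=f_0(r)+f_2(r)\cos2\phi\,.
\]

The tails of the two series \eqref{eq:ab} tend to zero. Hence $G_\infty$ has integral zero over every horizontal or vertical line that misses the origin. Now a radial function $f=O(r^{-2})$ with vanishing line integrals is zero, because
\[
\int_{r_0}^\infty\frac{r_0\,dx}{x\sqrt{x^2-r_0^2}}\int_\R f\,dt=\pi\int_{r_0}^\infty f(r)\,dr\,.
\]
Applied to $G_\infty(x,t)+G_\infty(t,x)$, this gives $f_0=0$. Write $G_\infty=(\partial_x^2-\partial_t^2)g$, where $g$ is radial and $g'(r)/r=-\int_r^\infty f_2(s)\,ds/s$. Then $\int\Delta g\,dt=\int G_\infty\,dt=0$. So $\Delta g=0$.
\end{proof}

\begin{definition}[\bf Central Charge]
We set $c=12\pi(\mathsf a-\mathsf b)$.
\end{definition}

Since $h_0\Omega=(1-U)\psi_0\Omega$, the limit points of $S_2^L$ are the harmonic functions $-\partial_x^2G_\infty$. So the rescaled spectral measures of $L^2h_0\Omega$, and of the side vector of $L^2h^{(m)}$, concentrate on $|k|=E$. (The second family is bounded by Proposition~\ref{prop:chain}.) For a smooth test function $\varphi$, put $F=\sum_z(\Delta\varphi)(z/L)\,\tau_zh^{(m)}$. We conclude that
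\be\label{eq:null}
\begin{aligned}
\|\wh F\Omega\|&\to0&&\text{if }\operatorname{supp}\varphi\subset\{t>0\}\,,\\
\|[F]\|&\to0&&\text{if }\operatorname{supp}\varphi\subset\{x>0\}\,.
\end{aligned}
\ee

\begin{lemma}[\bf No Energy at Infinity]\label{lem:tail}
Let $F_-$ and $F_+$ be observables in $|x|\leq KL$, lying in $t\leq-\varepsilon L$ and $t\geq\varepsilon L$ respectively. Suppose that the vectors $T^{-\varepsilon L/2}\wh F_+\Omega$ and $T^{-\varepsilon L/2}\wh F_-^*\Omega$ are bounded, and that so are the side vectors of $F_-F_+$ relative to the lines $x=\pm2KL$. Then for $\Lambda>8K$,
\[
\limsup_{L\to\infty}\ L\,\Big|\Big\langle\wh F_-^*\Omega,\Big(H-\sum_{|x|<\Lambda L}h_x\Big)\wh F_+\Omega\Big\rangle\Big|\leq\frac C\Lambda\,.
\]
\end{lemma}

\begin{proof}
The operator in brackets is $\psi_{\Lambda L}+\opsi_{1-\Lambda L}$. Treat the first term as in the proof of Proposition~\ref{prop:side}, and apply the Schwarz inequality across $x=\Lambda L/2$. By \eqref{eq:sideG}, the side vector of $\psi$ has norm $O(1/\Lambda L)$. The second term is its mirror image.
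\end{proof}

\section{The Operator Product Expansion}\label{sec:OPE}

By \eqref{eq:split}, we can pass to a subsequence along which every $S_n^L$ converges locally weakly on the split configurations. Call the limits $S_n$. They are real. On chains the convergence is locally uniform, because $S_n^L$ is equicontinuous in each difference $z_{j+1}-z_j$.

\subsection{Harmonicity}
Fix a chain $z_1,\dots,z_n$, and consider $F(z)=S_{n+1}(z,z_1,\dots,z_n)$. Suppose that $t_{j-1}<t<t_j$. If $x<x_j$, then $z$ forms a chain with the points above it. If $x>x_{j-1}$, it forms a chain with the points below it. The same holds with $x$ and $t$ exchanged. So the configuration splits, unless $z$ is one of the \emph{grid points} $x_k+it_j$. By \eqref{eq:split}, $F$ grows at most polynomially near these points. The Schwarz inequality also gives $F=O(|z|^{-2})$ at infinity.

\begin{lemma}\label{lem:harm}
Away from the grid points, $F$ is harmonic in $z$ and in each $z_j$.
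\end{lemma}

\begin{proof}
All variables are smeared with test functions. If $z$ is separated from the whole chain by a horizontal or vertical line, then $\Delta_zF=0$ by \eqref{eq:null}.

Let $t_{j-1}<t<t_j$. First take $z$ far to the left of $z_j$. Then $\Delta_zF$ is analytic in the horizontal translation of $z_1,\dots,z_{j-1}$. It vanishes when these points lie between $z$ and $z_j$, and hence for every translation. Next let $x>x_{j-1}$. Then $\Delta_zF$ is analytic in the horizontal translation of $z_j,\dots,z_n$, and we have just seen that it vanishes when these points lie far to the right. So it vanishes for $x>x_{j-1}$. The region $x<x_j$, and the regions with $x$ and $t$ exchanged, are treated alike.

In particular $S_{n+1}$ is harmonic in each variable on chains. So $\Delta_{z_j}F$ is harmonic in $z$ and vanishes for $z$ in an open set. It therefore vanishes identically.
\end{proof}

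\begin{proposition}[\bf Rationality]\label{prop:rat}
On chains, $S_n$ is a symmetric rational function of the $z_j$ and $\overline z_j$, homogeneous of degree $-2n$. It has the form
\be\label{eq:pf}
S_{n+1}(z,z_1,\dots,z_n)=\sum_j\sum_{p\geq1}\frac{C_{j,p}}{(z-z_j)^p}+\text{\rm complex conjugate}\,.
\ee
Each $C_{j,p}$ is holomorphic in $z_j$, and $2\pi C_{j,1}+\partial_{z_j}S_n$ is independent of $z_j$.
\end{proposition}

\begin{proof}
At a grid point $z_*$, the singular part of $F$ is a finite combination of $\log|z-z_*|$ and of negative powers of $z-z_*$ and its conjugate. The coefficients are smooth functions of the chain. If $z_*=x_k+it_j$ with $k\neq j$, then $\Delta_{z_k}$ would raise the order of the leading singularity by two. By Lemma~\ref{lem:harm}, there is no singularity at such a point.

At $z_*=z_j$, the equation $\Delta_{z_j}F=0$ gives $4p\,\overline\partial_{z_j}C_{j,p}+\Delta_{z_j}C_{j,p+1}=0$ for $p\geq1$. By descending induction, $C_{j,p}$ is holomorphic in $z_j$. Since $F$ vanishes at infinity, it equals the right side of \eqref{eq:pf} plus $\sum_j\ell_j\log|z-z_j|$.

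Lemma~\ref{lem:tail} yields the Ward identity
\[
\int_\R F(x+it)\,dx=-\sum_{j:\,t_j>t}\partial_{t_j}S_n\,.
\]
The logarithms contribute $\pi\sum_j\ell_j|t-t_j|$ to the left side, and every other term is piecewise constant in $t$. Hence $\ell_j=0$. The jump at $t_j$ gives
\[
2\pi i\,(C_{j,1}-\overline C_{j,1})=-i(\partial_{z_j}-\overline\partial_{z_j})S_n\,.
\]
So $2\pi C_{j,1}+\partial_{z_j}S_n$ is real. As it is holomorphic in $z_j$, it does not depend on $z_j$.

By \eqref{eq:pf}, the product of $S_n$ with a high power of $\prod_{j<k}|z_j-z_k|^2$ is a polynomial in each variable, and hence a polynomial. It is symmetric, because \eqref{eq:pf} holds for every position of $z$ in the chain. Finally, $\lambda^{2n}S_n(\lambda z)$ is a Laurent polynomial in $\lambda>0$. By \eqref{eq:split} it is bounded, so it is constant.
\end{proof}

\begin{lemma}[\bf Positivity]\label{lem:pos}
The rational functions $S(\overline z{}'_1,\dots,\overline z{}'_k,z_1,\dots,z_n)$ form a positive semidefinite kernel on configurations in the upper half-plane.
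\end{lemma}

\begin{proof}
If $z$ and $z'$ are chains, the lattice limit at $(\overline z{}',z)$ is a Gram kernel. We show by induction on $k$ that it equals the rational function. For $k\leq1$ this is \eqref{eq:pf}. For $k>1$, translate $\overline z{}'$ far to the left. Its highest point then forms a chain with $z$, so the case $k-1$ applies. Both sides are analytic in the translation.

Thus the kernel is positive on an open set. A real-analytic kernel that is positive on an open set is positive on the connected component containing it: the Taylor series of the associated vectors converge wherever those of the kernel do, so the vectors continue along paths. This is Glaser's argument \cite{Glaser}.
\end{proof}

\subsection{The Singular Terms}
In any one variable, let $\sT$ stand for $-2\pi$ times the holomorphic half of \eqref{eq:pf}, and $\overline\sT$ for $-2\pi$ times the other half.

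\begin{proposition}\label{prop:OPE}
Inside all correlations, $\sT(z)\overline\sT(z')$ is regular at $z=z'$, and
\be\label{eq:OPE}
\sT(z)\sT(z')=\frac{\bc_+/2}{(z-z')^4}+\frac{2\,\sT(z')}{(z-z')^2}+\frac{\partial\sT(z')}{z-z'}+O(1)\,.
\ee
The insertion $\bc_+$ does not depend on $z'$. The conjugate relation holds for $\overline\sT$, with an insertion $\bc_-$.
\end{proposition}

\begin{proof}
The first claim holds because $C_{j,p}$ is holomorphic in $z_j$. Let $O_p(z')$ be the coefficient of $(z-z')^{-p}$ in $\sT(z)\sT(z')$. Up to a factor, it is a Taylor coefficient of the pair of fields multiplied by a high power of $|z-z'|^2$. So for $\Im z'>0$ it defines a vector in the Hilbert space of Lemma~\ref{lem:pos}.

By homogeneity, the norm of this vector is proportional to $(\Im z')^{p-4}$. Upward translation is a semigroup of self-adjoint contractions. Therefore $O_p=0$ for $p>4$, the vector $O_4$ is constant, and $O_p\to0$ at infinity for $p<4$. Proposition~\ref{prop:rat} now gives $O_1=\partial\sT$.

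The product is symmetric in $z$ and $z'$. Comparing the poles of order three gives $2O_3=\partial O_4=0$. Comparing the simple poles gives $2O_1=\partial O_2$, so that $O_2=2\sT$.
\end{proof}

\section{The Central Term}\label{sec:central}

The insertions $\bc_\pm$ need not be numbers, since we do not know that the limit clusters. We use the monotonicity in Theorem~\ref{thm:corner} to carry their sum back to the lattice scale, where W2 applies.

\begin{proposition}\label{prop:central}
Inside all correlations, $\bc_++\bc_-=2c$.
\end{proposition}

\begin{proof}
Let $X$ be a product of factors $L^2\tau_{Lz_j}h^{(m)}$, averaged with a real test function over chains in the open first quadrant. We also allow $X=1$. Then $\nb X\leq C$. Write $S(X)=\lim\mu(X)$, and let $\gamma(X)$ be the limiting correlation of $X$ with $(\bc_++\bc_-)/8\pi^2$. By \eqref{eq:OPE}, as $z-z'\to0$ with $z,z'$ well below $X$,
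\be\label{eq:lead}
S(z,z',X)=\gamma(X)\Re\frac1{(z-z')^4}+\gamma'(X)\Im\frac1{(z-z')^4}+O(|z-z'|^{-2})\,,
\ee
for some number $\gamma'(X)$. The error is uniform, by the norms of the vectors $O_p$. We must show that $\gamma(X)=(3/\pi)(\mathsf a-\mathsf b)S(X)$.

Apply \S\ref{sec:corner} to $A=1+\varepsilon X$, with $|\varepsilon|\leq1$. Then $I_\varepsilon(s,r)$ is a bounded polynomial of degree four in $\varepsilon$. A prime on $I$ denotes its derivative at $\varepsilon=0$. Put $R=\sigma L$. We compute
\[
\Phi=I'(R,\infty)-I'(R,R/K)
\]
in two ways. The limits are taken in the order $L\to\infty$, $\sigma\to0$, $K\to\infty$, $s\to\infty$.

\emph{First computation.} By Proposition~\ref{prop:two}, both $I_0(s,\infty)$ and $I_0(R,\infty)$ tend to $\mathsf a$. Likewise $I_0(s^2,s)$, $I_0(R,s)$, and $I_0(R,R/K)$ all tend to $\mathsf b$. Consider the three differences
\[
I_\varepsilon(s,\infty)-I_\varepsilon(R,\infty)\,,\quad
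I_\varepsilon(s^2,s)-I_\varepsilon(R,s)\,,\quad
I_\varepsilon(R,R/K)-I_\varepsilon(R,s)\,.
\]
By Theorem~\ref{thm:corner}, each is at least $-o(1)$ for all $|\varepsilon|\leq1$. Each is $o(1)$ at $\varepsilon=0$, and has a bounded second derivative. So each has first derivative $o(1)$, and
\[
\Phi=I'(s,\infty)-I'(s^2,s)+o(1)\,.
\]

Let $N_\varepsilon=\bE\,\one_{0\leq y\leq M}\|\zeta_M\|^2$. We claim that $G(x,t)-N_\varepsilon G_0(x,t)\to0$ for fixed $x,t$, as $L\to\infty$. Subtract from $\psi_y$ its average over $[y,y+l)$. By Theorem~\ref{thm:corner}b, this changes $G$ and $G_0$ by $O(l^{-1/2})$. What remains is a finite combination of the $h_{y'}$. On $\zeta_M$, we may replace it by a local operator, by \eqref{eq:kI} with a fixed large $m$. The claim then follows from \eqref{eq:unique}.

The derivative of $N_\varepsilon$ at zero is $4\mu(X)$. With the domination in Theorem~\ref{thm:corner}a, we obtain
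\be\label{eq:first}
\Phi=4(\mathsf a-\mathsf b)S(X)+o(1)\,.
\ee

\emph{Second computation.} By \eqref{eq:window}, $\Phi$ is the derivative of
\[
\frac1R\sum_t(1-e^{-K|t|/R})\ \bE\lra{\eta(W),(qT)^{|t|}\eta(W)}\,,\qquad W=[y,y+R)\,.
\]
We introduce two more parameters $l$ and $l'$. They tend to infinity, first $l'$ and then $l$, after $\sigma\to0$ and before $K\to\infty$. Subtract $l^{-1}\eta([y,y+lR))$ from $\eta(W)$. By Theorem~\ref{thm:corner}b, the error is $O(l^{-1/2})$. For windows inside $[0,M]$, the result is $h$ smeared with a Lipschitz function of compact support on the scale $R$.

The derivative is twice the scalar product of a vacuum vector and a vector linear in $X$, and both are bounded. So we may discard any part on which the vacuum vector is small. We discard the windows that meet an end of $[0,M]$; they have mass $O(l\sigma)$. We also discard the times $|t|<R/l'$ and $|t|>l'R$, using Proposition~\ref{prop:two}.

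What remains is an average of $S(z,z',X)$ and of its mirror image. Here $z-z'$ and its imaginary part are of order $\sigma$, and both points are at least a unit distance below $X$. As $\sigma\to0$, only the leading terms of \eqref{eq:lead} survive. The term with $\gamma'$ is odd in $x$, and it drops out. Now $\Re z^{-4}=-\partial_x^2g$, where
\[
g(x,t)=\frac1{12}\int|k|\,e^{ikx-|kt|}\,dk\,.
\]
Let $\wh\chi$ be the Fourier transform of $(1-|x|)_+$. Removing the cutoffs gives
\[
\Phi=4\gamma(X)\cdot\frac16\int\wh\chi(k)\,\frac{K}{|k|+K}\,dk+o(1)=\frac{4\pi}3\gamma(X)+o(1)\,.
\]
Comparison with \eqref{eq:first} proves the claim for $X$. By rationality it holds in all correlations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
A correlation is the sum of its principal parts in any one variable. So Proposition~\ref{prop:OPE} gives the recursion \eqref{eq:BPZ} and its conjugate, with $\bc_\pm$ in place of the central charges. By Proposition~\ref{prop:central}, we can write $\bc_\pm=c\pm\boldsymbol\delta$. Thus $S_n$ results from applying to $V_n^{c+\delta,c-\delta}$ the linear functional $p\mapsto\lra{p(\boldsymbol\delta)}$ on polynomials in $\delta$.

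Apply Lemma~\ref{lem:pos} to $p(\boldsymbol\delta)$, to $p(\boldsymbol\delta)\sT$, and to $p(\boldsymbol\delta)\overline\sT$. It shows that the functional is nonnegative on $|p|^2$ and on $(c\pm\delta)|p|^2$. So $c\geq0$, and the functional is given by a probability measure $\nu$ on $[-c,c]$. This measure is symmetric, because the $S_n$ are real.

Now apply Lemma~\ref{lem:pos} to $p(\boldsymbol\delta)$ times any combination of products of $\sT$. Polynomials are dense in $C([-c,c])$. Hence the correlations \eqref{eq:BPZ} with central charge $c+\delta$ are reflection positive for every $\delta$ in the support of $\nu$. After a Cayley transformation, this says that the vacuum module of the Virasoro algebra is unitary. By \cite{FQS}, we have $c+\delta\in\cU$. By symmetry, also $c-\delta\in\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $g$ be a smooth function supported in $(-1,1)$, whose integer translates sum to one. Put $h^g=\sum_yg(y/L)h_y$ and $\xi=ZT^{2L}\wh X_L\Omega$, and consider
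\[
f_L(u,v)=L\,\lra{U^{Lu}\xi,\,h^gU^{Lv}\xi}\,.
\]
Use Corollary~\ref{cor:smear} with one of $A_1,A_2$ equal to $1$. It shows that $f_L$, smeared over $|v|>3$, is bounded and analytic for $u$ in a fixed strip. The same holds with $u$ and $v$ exchanged.

If $u,v>3$, a vertical line separates $h^g$ from the remaining observables, whose product is bounded by one. As $c=0$, the side vector of $Lh^g$ tends to zero. So $f_L\to0$ there. By analyticity, $f_L\to0$ in the sense of distributions on $\{v>3\}$, and then on $\{|u|>3\}$.

If $v-u>6$, each point $(u+j,v+j)$ with $j\in\Z$ lies in one of these two sets. Sum over $j$, and apply Lemma~\ref{lem:tail}. We find that $L\lra{\xi,HU^{Ls}\xi}\to0$ in the sense of distributions for $s>6$. By analyticity, the same holds at $s=0$. So the spectral measure of $\wh X_L\Omega$ gives vanishing mass to every compact subset of $\{0<LH<\infty\}$, which proves the theorem.
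\end{proof}

\end{document}
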